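\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Td}{\mathbb{T}^d}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Fs}{\mathscr{F}}
\newcommand{\Es}{\mathscr{E}}
\newcommand{\pt}{\partial_t}
\newcommand{\pz}{\partial_\zeta}
\newcommand{\dv}{\operatorname{div}}
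\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Vanishing depth for water waves]{On finite time vanishing of the depth for gravity-capillary water waves in two and three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider irrotational water waves with surface tension over a flat bottom, in two and three space dimensions. We prove that the depth can vanish in finite time. For every integer $\ell\geq3$ we construct a $C^\infty$ solution whose free surface reaches the bottom at one point, with
$$h(t,x)\sim\lambda(t)^2\,Q\Big(\frac{x}{\lambda(t)}\Big),\qquad Q(y)=1+|y|^2,\qquad \lambda(t)=(T-t)^{\frac\ell2}.$$
The velocity gradient blows up like $(T-t)^{-1}$, while the surface stays bounded in $C^s$ for all $s<4-4/\ell$. Without gravity, reflection in the bottom gives a free liquid sheet which ruptures at a point. The rates come from the tail computation that Ghoul, Ibrahim and Nguyen used for the supercritical harmonic heat flow. We improve the resulting profile to infinite order, and we correct it to an exact solution by an energy method based on the Hessian of the Hamiltonian.
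\end{abstract}

\maketitle

\section{Introduction.}

We consider a layer of ideal liquid on a flat bottom, moving under gravity and surface tension. Let $d\in\{1,2\}$ and $\Td=(\Rb/L\mathbb Z)^d$ with $L>0$. The liquid fills
$$\Omega_t=\{(x,z)\in\Td\times\Rb:\ 0<z<h(t,x)\}.$$
Its velocity is $u=\nabla_{x,z}\phi$, where $\phi$ is harmonic and $\partial_z\phi=0$ on $\{z=0\}$. Let $\psi$ be the trace of $\phi$ on the free surface. With unit density, unit surface tension and gravity $g\geq0$, the Euler equations read (see \cite{Lannes})
\begin{equation}\label{WW}
\left\{\begin{aligned}
\pt h&=G(h)\psi,\\
\pt\psi&=\kappa(h)-gh-K(h,\psi).
\end{aligned}\right.
\end{equation}
Here $\nabla=\nabla_x$ and
\begin{gather*}
G(h)\psi=-\dv\Pi(h)\psi,\qquad \Pi(h)\psi=\int_0^h\nabla\phi\,dz,\\
\kappa(h)=\dv\frac{\nabla h}{\sqrt{1+|\nabla h|^2}},\qquad
K(h,\psi)=\frac{|\nabla\psi|^2}{2}-\frac{(G(h)\psi+\nabla h\cdot\nabla\psi)^2}{2(1+|\nabla h|^2)}.
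\end{gather*}
We write \eqref{WW} as $\pt U=F(U)$ with $U=(h,\psi)$. By Zakharov \cite{Zak}, $F=\Jc H'$, where $\Jc(a,b)=(b,-a)$ and
$$H(U)=\int_{\Td}\Big(\frac12\psi\,G(h)\psi+\frac g2h^2+\sqrt{1+|\nabla h|^2}\Big)dx.$$

From the Cauchy theory we use only the following standard fact.
\begin{itemize}
\item[(LE)] Data $(h,\psi)\in C^\infty(\Td)^2$ with $\min h>0$ generate a $C^\infty$ solution of \eqref{WW} on some time interval.
\end{itemize}
See Schweizer \cite{Sch} for the periodic layer, and also \cite{CS07,ABZ,PN}. The last two papers are written on $\Rb^d$, and their arguments, including the propagation of regularity, are the same on $\Td$. Positive depth is assumed throughout this theory, and a lower bound on the depth is part of the continuation criteria \cite{Lannes,PN}. This leaves a basic question: \emph{can a smooth solution of \eqref{WW} reach the bottom in finite time?} For $g=0$ the bottom acts as a plane of symmetry, and one is asking whether a sheet of ideal liquid can rupture under inertia and capillarity alone.

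The best known breakdown mechanism for water waves is the splash, found by Castro, C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano \cite{CCFGG13,CCFGG12} and extended to three dimensions by Coutand and Shkoller \cite{CS14}. In a splash, two parts of the surface meet across the vacuum, and no fluid has to be expelled. Recent works treat angled crests \cite{CEG}, collapsing cavities \cite{LY} and self-similar capillary waves \cite{CCGGP}.

For contact across a layer of fluid, the published theorems we know are obstructions. Fefferman, Ionescu and Lie \cite{FIL} and Coutand and Shkoller \cite{CS16} exclude a splash of a two-fluid interface that stays regular enough. The closest result to ours is due to Geng and Granero-Belinch\'on \cite{GG}. They show for internal waves that the depth cannot vanish while the interface and the tangential velocity stay sufficiently smooth. On the other side, Burton and Taborek \cite{BT} observed a self-similar pinch-off of two-dimensional inviscid sheets numerically. Liu and Pego \cite{LP} discuss the splitting of a liquid mass in their survey of possible singularities. Necks with a parabolic profile appear in the formal analysis of Hele-Shaw pinching by Almgren, Bertozzi and Brenner \cite{ABB}; see also \cite{TF} for rupture in the thin-film equation.

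Our approach comes from a different subject. For the harmonic heat flow in dimension at least $7$, Ghoul, Ibrahim and Nguyen \cite{GIN} obtained blowup by concentration of a steady state which approaches a singular steady state like $|y|^{-\gamma}$. Following \cite{RS,MRR}, they derived the rates $(T-t)^{\ell/\gamma}$ from the tails of the generalized kernel of the linearized operator. Rates of this kind go back to Herrero and Vel\'azquez \cite{HV}. We show that a thin capillary layer has the same structure, with $\gamma=2$, and we use it to answer the question above.

We call $h_0\in C^\infty(\Td)$ a \emph{contact profile} if $h_0>0$ on $\Td\setminus\{0\}$ and if, near $0$, $h_0$ is radial and
\begin{equation}\label{h0}
h_0=|x|^2+O(|x|^4),\qquad \kappa(h_0)-gh_0=2d .
\end{equation}
For $d=1$, radial means even. Thus $h_0$ is a piece of a capillary equilibrium near $0$ (a spherical cap if $g=0$), and it is an arbitrary positive function elsewhere.

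\begin{theorem}[Vanishing depth with quantized rates]\label{thm}
Let $d\in\{1,2\}$, $g\geq0$, let $\ell\geq3$ be an integer and let $h_0$ be a contact profile. There exist $T,\delta>0$ and a solution $(h,\psi)\in C^\infty([0,T)\times\Td)$ of \eqref{WW}, with $h>0$, which has the following properties.

\noindent $(i)$ (Profile) With $Q(y)=1+|y|^2$ and $\lambda(t)=(T-t)^{\ell/2}$, we have near $x=0$
$$h(t,x)=\lambda(t)^2Q\Big(\frac x{\lambda(t)}\Big)\Big[1+O\big((T-t+|x|)^\delta\big)\Big].$$
Moreover $\min h(t,\cdot)=(T-t)^\ell(1+o(1))$ as $t\to T$.

\noindent $(ii)$ (One contact point) On $\{x\neq0\}$, $h$ and $\nabla\psi$ are smooth up to $t=T$, and $h(T,x)>0$. One can arrange that $h(T,\cdot)=h_0$ outside any given neighborhood of $0$.

\noindent $(iii)$ (Blowup) As $t\to T$,
$$\frac{\ell-o(1)}{T-t}\leq\|\nabla_{x,z}u(t)\|_{L^\infty(\Omega_t)}\leq\frac C{T-t}.$$

\noindent $(iv)$ (Regularity up to contact) On $[0,T)$, $h(t)$ is bounded in $C^s(\Td)$ for every $s<4-\frac4\ell$, and $u(t)$ is bounded in $C^s(\Omega_t)$ for every $s<1-\frac2\ell$.
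\end{theorem}

\begin{remark}
For $g=0$, the even extension of $\phi$ to $\{|z|<h\}$ solves the Euler equations with two capillary free surfaces. For $d=2$ this is a three-dimensional liquid sheet whose faces meet at an isolated point. For $d=1$ it is a periodic strip which pinches into a row of drops. The curvature stays bounded in both cases.
\end{remark}

\begin{remark}
At a minimum point of $h$ we have $\pt h=\int_0^h\partial_z^2\phi\,dz$. Hence
$$\min h(t)\geq\min h(0)\,\exp\Big(-\int_0^t\|\nabla_{x,z}u\|_{L^\infty}dt'\Big),$$
and a Lipschitz bound on $u$ prevents contact. Since $\ell$ is arbitrary, $(iv)$ shows that no H\"older bound with exponent less than $1$ does, even together with a $C^{4-\varepsilon}$ bound on the surface.
\end{remark}

\begin{remark}
Any positive surface tension and any positive curvature at the contact point reduce to our normalization by rescaling $t$ and $(x,z)$, which changes only $L$ and $g$. Surface tension is essential to the proof. We make no claim about pure gravity waves, or about the stability of these solutions.
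\end{remark}

\noindent - \textbf{Notation.} The map $(h,\psi)(t)\mapsto(h,-\psi)(T-t)$ preserves \eqref{WW}. \emph{From now on the singular time is $t=0$, and we work on $0<t\leq r_0$.} Here $r_0\leq1/10$ is small, and $h_0$ is radial and satisfies \eqref{h0} on the ball $\{|x|\leq4r_0\}$. Let $|x|_*^2$ be a smooth function on $\Td$, equal to $|x|^2$ on this ball and positive outside. We set
$$\lambda=t^{\ell/2},\quad \rho^2=\lambda^2+|x|_*^2,\quad R^2=t^2+|x|_*^2,\quad
\omega=\Big(\frac\rho R\Big)^{\frac14},\quad \tau=\frac{R^\ell}{\rho^2}+R^{\frac12}.$$
Then
\begin{equation}\label{gain}
R^\ell\lesssim\rho^2\lesssim R^2,\qquad \omega+\tau\lesssim1,\qquad \tau\omega\lesssim R^{1/8}.
\end{equation}
The last bound follows from $R^\ell\rho^{-2}\lesssim(R^{\ell/2}/\rho)^{1/4}$ and $\ell\geq3$. We fix a smooth cutoff $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\chi_a=\chi(|x|/a)$. We write $O(t^\infty)$ for a function whose derivatives of all orders are $O(t^N)$ for every $N$. The $L^2$ norm and product are $\|\cdot\|$ and $\la\cdot,\cdot\ra$. Finally, $|\cdot|_a$ is the Hilbert norm of
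$$\Hb^a=H^{1+\frac{3a}2}(\Td)\times H^{\frac12+\frac{3a}2}(\Td).$$
In this scale $\Hb^0$ is the energy space, and $F$ loses one unit.

\medskip
\noindent - \textbf{Strategy of the proof.} The first two items are formal and serve only as a guide.

\noindent $(i)$ \textit{Steady states.} A thin layer is described by $\pt h+\dv(h\nabla\psi)=0$ and $\pt\psi+\frac12|\nabla\psi|^2=\Delta h$. The surfaces $\lambda^2Q(x/\lambda)=\lambda^2+|x|^2$ are at rest for this system, and they converge to the singular state $|x|^2$. Linearizing at $|x|^2$ with a perturbation $\dv(x\mu(t,r))$, $r=|x|$, gives
\begin{equation}\label{P0}
P_0\mu:=\pt^2\mu+r^2\Delta_D^2\mu=0,
\end{equation}
where $\Delta_D$ is the radial Laplacian in dimension $D=d+2$.

\noindent $(ii)$ \textit{Tail computation.} As in \cite{GIN}, we start from the scaling mode $T_0=1$ and solve $r^2\Delta_D^2T_{k+1}=-T_k$. The sum $\sum b_k(t)T_k$ solves \eqref{P0} when $b_k''=b_{k+1}$. It is finite exactly when $b_0$ is a polynomial. Since $b_0$ is proportional to the depth at $x=0$, this leads to $\lambda^2=t^\ell$. The condition $\ell\geq3$ says that $\lambda$ is much smaller than the self-similar scale $|x|\sim t$, so the concentration is of type II.

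\noindent $(iii)$ \textit{Improvement to infinite order.} We invert $\pt^2+\rho^2\Delta^2$ approximately, first at the scale $\lambda$ and then at the scale $t$. By \eqref{gain}, each step gains a power of $R$. A Taylor expansion in time then leaves an error $O(t^\infty)$.

\noindent $(iv)$ \textit{Control of the remainder.} Unlike \cite{GIN}, we can use reversibility and solve away from the singular time. This idea is due to Merle \cite{Merle}. It was combined with high order approximate solutions in \cite{KST,Per,BMP}, and a similar scheme gives multi-solitons for water waves \cite{MRT}. What we need is that perturbations grow at most like a fixed power of $t$, although the depth degenerates. This follows from one sharp estimate on the Hessian of $H$. Higher norms are reached through time derivatives, as in \cite{Sch,MRT}. All other estimates may lose powers of $t$.

\medskip
Section \ref{sec:2} builds the approximate solution. Section \ref{sec:3} deduces Theorem \ref{thm} from a uniform bound on the remainder, which is proved in Section \ref{sec:4}. The two appendices contain the linear estimates used there.

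\section{Construction of an approximate solution.}\label{sec:2}

\subsection{Admissible functions and the flux operator.}

\begin{definition}[Admissible function]
A \emph{weight} $\nu$ is a finite sum of monomials $\rho^aR^b$, $a,b\in\Rb$. We write $f\in S(\nu)$ if $f$ is smooth on $(0,r_0]\times\Td$ and
$$|\pt^i\partial_x^\alpha f|\lesssim_{i,\alpha}\nu R^{-i}\rho^{-|\alpha|}\quad\text{for all }i,\alpha.$$
If $f$ also depends on $\zeta\in[-1,1]$, we ask the same of all its $\zeta$-derivatives. The elements of $\Fs=\bigcap_NS(R^N)$ are called \emph{flat}.
\end{definition}

Weights multiply under products, $\pt$ divides the weight by $R$, and $\nabla$ divides it by $\rho$. By \eqref{gain} we have $t^\ell\in S(R^\ell)$, $\rho^a\in S(\rho^a)$ and $\pt\rho^2\in S(\tau\rho^2/R)$. The cutoffs $\chi_\lambda$, $\chi_t$ and $\chi(R/r)$ lie in $S(1)$, the last one uniformly in $r$. The flat functions are the smooth functions on $[0,r_0]\times\Td$ that vanish to infinite order at $(0,0)$. In particular, an element of $S(\nu)$ that vanishes near $(0,0)$ is flat.

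We say that $h$ is a \emph{layer} if $h\in S(\rho^2)$ and $h\gtrsim\rho^2$. We put $\Pi^\sharp(h)\psi=\Pi(h)\psi-h\nabla\psi$.

\begin{lemma}[Flux in a thin layer]\label{lem:flux}
Let $h$ be a layer and $\nabla\psi\in S(\nu)$.

\noindent $(i)$ We have $\phi(x,\zeta h)=\psi+\Phi$ with $\Phi\in S(\rho^3\nu)$, and $\Pi^\sharp(h)\psi\in S(\rho^4\nu)$.

\noindent $(ii)$ If $h+v$ is a layer and $v\in t^kS(\nu')$ with $k\geq0$, then $[\Pi^\sharp(h+v)-\Pi^\sharp(h)]\psi\in t^kS(\rho^2\nu\nu')$.

\noindent $(iii)$ If $h$ and $\psi$ are radial on $\{|x|\leq4r_0\}$, then on this ball the vector field $\Pi(h)\psi$ differs from its average under $O(d)$ by a flat field.
\end{lemma}

\begin{proof}
Extend $\phi$ evenly in $z$ and set $z=\zeta h$. Then $h^2\Delta_{x,z}=\pz^2+A_h$, where
$$A_h=h^2\Delta-2h\nabla h\cdot\nabla\,\zeta\pz+|\nabla h|^2(\zeta\pz)^2+(|\nabla h|^2-h\Delta h)\zeta\pz$$
maps $S(\nu)$ to $S(\rho^2\nu)$. We claim that for every weight $\nu$,
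\begin{equation}\label{claim}
(\pz^2+A_h)\Phi=f\in S(\nu),\quad\Phi|_{\zeta=\pm1}=0\quad\Longrightarrow\quad\Phi\in S(\nu).
\end{equation}
Let $I$ be the inverse of $\pz^2$ with Dirichlet conditions, and $\Phi_J=\sum_{j<J}(-IA_h)^jIf\in S(\nu)$. Then $\Psi=\Phi-\Phi_J$ solves the same problem with a source in $S(\rho^b)$, where $b\to\infty$ as $J\to\infty$.

Let $b\geq4$. Then $\Delta_{x,z}\Psi$ is bounded, and comparison with a multiple of $C-z^2$ gives $|\Psi|\lesssim1$. Where $\rho$ is below a small constant,
$$(\pz^2+A_h)\big(\rho^b(2-\zeta^2)\big)\leq-\rho^b.$$
The maximum principle therefore gives $|\Psi|\lesssim\rho^b$. The fluid domain is uniformly smooth at the scale $h(t,x)$, and $\rho$ is essentially constant at that scale. So Schauder estimates give the same bound for $h^{|\alpha|}\partial_x^\alpha\pz^j\Psi$. Differentiating the equation in $t$ and repeating the argument, we get
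$$|\pt^i\partial_x^\alpha\pz^j\Psi|\lesssim\rho^{b-i-2|\alpha|}\quad\text{if }b-i\geq4.$$
Since $b$ is arbitrary and $\nu$ is bounded below by a power of $\rho$, \eqref{claim} follows.

For $(i)$, apply \eqref{claim} with $f=-h^2\Delta\psi$, and use
$$\Pi^\sharp(h)\psi=\int_0^1(h\nabla\Phi-\zeta\pz\Phi\,\nabla h)\,d\zeta.$$
For $(ii)$, let $\Phi'$ correspond to $h+v$. Since $A_h$ is quadratic in $h$,
$$(\pz^2+A_{h+v})(\Phi'-\Phi)=-(A_{h+v}-A_h)\Phi-v(2h+v)\Delta\psi\in t^kS(\rho\nu\nu').$$
We divide by $t^k$, apply \eqref{claim} and use the same formula for $\Pi^\sharp$. For $(iii)$, note that each $\Phi_J$ is radial on the ball, because $I$ and $A_h$ are local in $x$ and commute with $O(d)$ there.
\end{proof}

\subsection{Structure of the limiting operator.}

In this subsection functions depend on $t,r>0$, and $R^2=t^2+r^2$. We write $f\in S_0(\nu)$ if $|\pt^i(r\partial_r)^jf|\lesssim\nu R^{-i}$ on $\{R\leq1\}$ for all $i,j$. We call $\mu$ an \emph{outer profile of order $N$} if
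\begin{equation}\label{outer}
\mu\in S_0(R^N),\qquad\partial_r\mu\in S_0\big(R^{N-1}(r/R)^{3/4}\big).
\end{equation}
A direct computation gives
\begin{equation}\label{indicial}
r^2\Delta_D^2r^k=p(k)r^{k-2},\qquad r^2\Delta_D^2(r^k\log r)=r^{k-2}\big(p(k)\log r+p'(k)\big),
\end{equation}
with $p(k)=k(k-2)(k+d)(k+d-2)$. We have $p(2)=0$, $p'(2)\neq0$, and $p(k)\neq0$ for $k>2$. This yields the following lemma.

\begin{lemma}[Generalized kernel]\label{lem:Tk}
There are functions $T_0=1$ and $T_k=r^{2k}(c_k\log r+c_k')$, $k\geq1$, with $r^2\Delta_D^2T_{k+1}=-T_k$. The finite sum
$$\mu_0=\frac1d\sum_{0\leq2k\leq\ell}\big(\pt^{2k}t^\ell\big)T_k(r)$$
solves $P_0\mu_0=0$. It is an outer profile of order $\ell-\varepsilon$ for every $\varepsilon>0$.
\end{lemma}

\begin{lemma}[Inversion of $P_0$]\label{lem:outer}
Let $N>2$ not be an integer, and let $f\in S_0(R^{N-2})$ be supported in $\{R\leq1/2\}$. Then $P_0\mu=f$ for some outer profile $\mu$ of order $N$.
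\end{lemma}

\begin{proof}
In Steps 1 to 4 we assume instead that $f$ is supported in $\{1/2\leq R\leq2\}$ and that all $\pt^i(r\partial_r)^jf$ are bounded. The constants depend only on these bounds. We view functions of $r$ as radial functions on $\Rb^D$, $D\in\{3,4\}$.

\smallskip\noindent\textbf{Step 1: Existence.}
On the radial part of $L^2(\Rb^D,r^{-2}dy)$, consider the closed form $\int|\Delta\mu|^2dy$ with domain $\{\Delta\mu\in L^2(\Rb^D)\}$. Since $D\geq3$, this domain contains all radial test functions. Let $A\geq0$ be the associated operator and
$$\mu(t)=\int_0^\infty\frac{\sin(s\sqrt A)}{\sqrt A}f(t+s)\,ds.$$
Then $\mu$ is smooth in $t\geq0$ with values in the form domain, it vanishes for $t\geq2$, and
\begin{equation}\label{dist}
\Delta^2\mu=r^{-2}(f-\pt^2\mu)\quad\text{in the sense of distributions on all of }\Rb^D.
\end{equation}

\smallskip\noindent\textbf{Step 2: Decay at infinity.}
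Let $e_k(\mu)=\int\la r\ra^{2k}(r^{-2}|\pt\mu|^2+|\Delta\mu|^2)dy$. We show by induction on $k$ that $e_k(\pt^i\mu)$ is bounded for all $i$. The case $k=0$ is Step 1. Let $w=\la r\ra^k\la\varepsilon r\ra^{-k}$, and let $e$ be the energy of $\mu$ with the bounded weight $w^2$ in place of $\la r\ra^{2k}$. Then
$$\frac12\frac{de}{dt}=\int\frac{w^2f\,\pt\mu}{r^2}+\int\Delta\mu\,\big(w^2\Delta\pt\mu-\Delta(w^2\pt\mu)\big).$$
We have $|\nabla^jw|\lesssim w\la r\ra^{-j}$, and elliptic estimates on unit balls give
$$\|w\la r\ra^{-1}\nabla\pt\mu\|^2\lesssim e+e_{k-1}(\pt\mu).$$
Hence $|de/dt|\lesssim1+e+e_{k-1}(\pt\mu)$. We integrate from $t=2$ and let $\varepsilon\to0$. The same argument applies to $\pt^i\mu$. By \eqref{dist}, all derivatives of $\mu$ decay faster than any power as $r\to\infty$.

\smallskip\noindent\textbf{Step 3: Behavior at the axis.}
Each $\pt^i\mu$ is radial and lies in $H^2_{loc}(\Rb^D)$ with $D\leq4$. It is therefore $O(r^{-1/4})$ near $r=0$, and the right side of \eqref{dist} is $O(r^{-9/4})$. Radial integration gives a particular distributional solution of size $O(r^{7/4})$. It differs from $\mu$ by a radial biharmonic function in a ball, that is, by $a+a'r^2$. Thus $\mu=a_0(t)+O(r^{7/4})$. By the equation, this estimate is stable under $\pt$ and $r\partial_r$.

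For $t,r\leq1/4$ we have $f=0$. We insert the expansion into \eqref{dist}, integrate from $r=0$ with the help of \eqref{indicial}, and iterate. For every $J$ we obtain there
\begin{equation}\label{expansion}
\mu=a_0(t)+\sum_{k=1}^Jr^{2k}\big(a_k(t)+\tilde a_k(t)\log r\big)+O(r^{2J+7/4}).
\end{equation}
The coefficients are smooth up to $t=0$, and the remainder is again stable under $\pt$ and $r\partial_r$.

\smallskip\noindent\textbf{Step 4: Removal of the low modes.}
Take $2J>N$ and expand the coefficients in \eqref{expansion} at $t=0$. Give $t^ir^{2k}$ and $t^ir^{2k}\log r$ the degree $i+2k$, and let $\pi$ be the sum of the terms of degree less than $N$. Fix $0<\varepsilon<\operatorname{dist}(N,\mathbb Z)$. Logarithms occur only for $k\geq1$, and $|\log r|\lesssim(R/r)^{1/4}(1+|\log R|)$. So by Step 3 and Taylor's formula, $\mu-\pi$ satisfies \eqref{outer} with order $N+\varepsilon$ on $\{R\leq1\}$. By Steps 2 and 3, it satisfies the same bounds with order $N-\varepsilon$ on $\{R\geq1\}$.

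The function $P_0\pi$ is a sum of terms of degree less than $N-2$. Near the origin it equals $-P_0(\mu-\pi)$, which is $O(R^{N-2})$ in the sector $t\sim r$. Hence $P_0\pi=0$.

\smallskip\noindent\textbf{Step 5: Summation.}
For $f$ as in the statement, a dyadic partition in $R$ gives $f=\sum_{j\geq0}2^{-j(N-2)}f_j(2^jt,2^jr)$, where the $f_j$ satisfy the assumptions above uniformly. Put
$$\mu=\sum_{j\geq0}2^{-jN}(\mu_j-\pi_j)(2^jt,2^jr).$$
The $j$-th term obeys \eqref{outer} with the extra factor $\min\{(2^jR)^\varepsilon,(2^jR)^{-\varepsilon}\}$. The sum of these factors is bounded, which proves the lemma.
\end{proof}

\subsection{Approximate inversion of the model operator.}

A \emph{radial field} is a smooth vector field $x\mu(t,|x|)$ supported in $\{|x|\leq2r_0\}$. It is the gradient of a radial function supported in the same ball, and
$$\nabla\dv(x\mu)=\Delta(x\mu)=x\Delta_D\mu.$$
Moreover $x\mu\in S(\nu)$ if and only if $\mu\in S(\nu/\rho)$. We set $P=\pt^2+\rho^2\Delta^2$ and
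\begin{gather*}
\Yc_N=S(\omega^2R^{N-1}),\qquad \Zc_N=S(\rho R^{N-1}),\\
\Xc_N=\{\text{radial fields }n\in S(\rho R^N):\ \nabla^2n\in\Yc_N\}.
\end{gather*}
Since $\rho=\omega^4R$, \eqref{gain} gives
\begin{equation}\label{incl}
S(\tau\rho R^{N-2})\subset S(\tau\omega^3R^{N-1})\subset\Yc_{N+1/8}.
\end{equation}

\begin{lemma}[Regularization at the scale $\lambda$]\label{lem:reg}
Let $\mu$ be an outer profile of order $N$, let $a(t)=\mu(t,0^+)$, and put $n=\chi_{r_0}x\,[\chi_\lambda a+(1-\chi_\lambda)\mu]$. Then $n\in\Xc_N$ and
$$Pn-\chi_{r_0}(1-\chi_\lambda)\,xP_0\mu\in\Yc_{N+1/8}.$$
\end{lemma}

\begin{proof}
Terms with a derivative on $\chi_{r_0}$ are flat. For $r\leq2t$, \eqref{outer} gives $\mu-a\in S_0(R^N(r/R)^{7/4})$. Since $\nabla^2(xa)=0$, we get $n\in S(\rho R^N)$ and $\nabla^2n\in S(\omega^3R^{N-1})$.

For $|x|\geq2\lambda$ the error is $\lambda^2\Delta^2n$, which has weight $R^\ell\rho^{-2}\omega^3R^{N-1}$. For $|x|\leq2\lambda$ we have $\tau\gtrsim1$, and each of $\pt^2n$, $\rho^2\Delta^2n$ and $(1-\chi_\lambda)xP_0\mu$ has weight $\omega^3R^{N-1}$. We conclude by \eqref{incl}.
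\end{proof}

\begin{lemma}[Approximate inverse of $P$]\label{lem:param}
Let $N>2$ not be an integer. For every radial field $f\in\Yc_N$ there is $n\in\Xc_N$ with $Pn-f\in\Yc_{N+1/8}$.
\end{lemma}

\begin{proof}
Write $\chi_tf/\rho^2=xq$, so that $|\pt^iq|\lesssim t^{N-3/2-i}\rho^{-5/2}$. Define
$$w(r)=-\int_r^\infty s^{1-D}\int_0^s\sigma^{D-1}q\,d\sigma\,ds,\qquad
\mu(r)=\int_0^rs^{1-D}\int_0^s\sigma^{D-1}w\,d\sigma\,ds.$$
Then $\Delta_D^2\mu=q$. Since $D>5/2$,
$$|\pt^iw|\lesssim t^{N-3/2-i}\rho^{-1/2},\qquad|\pt^i\mu|\lesssim t^{N-3/2-i}\rho^{3/2}.$$
Elliptic estimates on balls of radius $\rho/2$ bound the space derivatives. So $n_1=\chi_tx\mu$ lies in $S(R^{N-3/2}\rho^{5/2})$, and hence in $\Xc_N$. For $|x|\leq t$ we have $f-Pn_1=-\pt^2n_1$, and for $|x|\geq t$ we have $\rho\sim R$. Therefore
$$f-Pn_1=xf_1,\qquad f_1\in S(R^{N-2}).$$

Apply Lemma \ref{lem:outer} to $\chi(2R/r_0)(1-\chi_\lambda)f_1$, and then Lemma \ref{lem:reg}. This gives $n_2\in\Xc_N$ with $Pn_2-(1-\chi_\lambda)^2xf_1\in\Yc_{N+1/8}$. The rest of $xf_1$ is supported in $\{|x|\leq2\lambda\}$, where $\tau\gtrsim1$. It lies in $\Yc_{N+1/8}$ by \eqref{incl}. We take $n=n_1+n_2$.
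\end{proof}

\subsection{The approximate solution.}

Fix an irrational number $\delta\in(0,1/16)$.

\begin{proposition}[Approximate solution of infinite order]\label{prop:app}
If $r_0$ is small, there is a smooth pair $\tilde U=(\tilde h,\tilde\psi)$ on $(0,r_0]\times\Td$ with the following properties.

\noindent $(i)$ $\tilde h$ is a layer, $\tilde h(0,x)=h_0(x)$ for $|x|\geq2r_0$, and for all $\varepsilon>0$,
\begin{equation}\label{appbounds}
\tilde h-\rho^2\in S(\rho^2R^\delta),\qquad\nabla\tilde\psi\in S(\rho/R)\cap S(R^{\ell-1-\varepsilon}/\rho).
\end{equation}
Every derivative of $\tilde U$ is bounded by a power of $1/t$.

\noindent $(ii)$ The error $e=\pt\tilde U-F(\tilde U)$ is $O(t^\infty)$, and its first component has zero mean.
\end{proposition}

We look for $h$ in the form $h_0+\dv m$, and we measure the error by
$$E_1=\pt m+\Pi(h)\psi,\qquad E_2=\pt\psi+gh-\kappa(h)+K(h,\psi).$$
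Thus $e=(\dv E_1,E_2)$. The pair $(m,\psi)$ is \emph{admissible} if
$$h\gtrsim\rho^2,\qquad h-\rho^2\in S(\rho^2R^\delta),\qquad\nabla\psi\in S(\tau\rho/R).$$
It has \emph{accuracy $N$} if $E_1\in\Zc_N$ and $\rho^2\nabla E_2\in\Yc_N$.

\begin{lemma}[Effect of a correction]\label{lem:incr}
Let $(m,\psi)$ be admissible and $N\geq\ell+\delta$. Let $n\in\Xc_N$, $v=\dv n$ and $\nabla\theta\in S(R^{N-1}/\rho)$, and assume $h+v\gtrsim\rho^2$. Then $(m+n,\psi+\theta)$ is admissible. With $q=\rho^2\nabla\theta+v\nabla\psi\in\Zc_N$, its errors $E_1',E_2'$ satisfy
\begin{align}
E_1'-E_1-(\pt n+q)&\in\Zc_{N+\delta},\label{incr1}\\
\rho^2\nabla(E_2'-E_2)-(\pt q-\rho^2\Delta^2n)&\in\Yc_{N+\delta}.\label{incr2}
\end{align}
\end{lemma}

\begin{proof}
We have $v\in S(R^N)\subset S(\rho^2R^\delta)$ and $R^{N-1}/\rho\lesssim\tau\rho/R$. So the new pair is admissible. The left side of \eqref{incr1} equals
$$(h+v-\rho^2)\nabla\theta+\Pi^\sharp(h+v)\theta+[\Pi^\sharp(h+v)-\Pi^\sharp(h)]\psi.$$
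The first term is in $\Zc_{N+\delta}$. The other two are in $\rho^2\Zc_N$ by Lemma \ref{lem:flux}.

We turn to \eqref{incr2}. First,
$$\rho^2\pt\nabla\theta-\pt q=-(\pt\rho^2)\nabla\theta-\pt(v\nabla\psi)\in S(\tau\rho R^{N-2}).$$
Next, $G(h)\psi+\nabla h\cdot\nabla\psi$ lies in $S(\tau\rho^2/R)$ for both pairs, and its increment lies in $S(R^{N-1})$. The increment of $(1+|\nabla h|^2)^{-1}$ lies in $S(R^N)$, and that of $|\nabla\psi|^2$ lies in $S(\tau R^{N-2})$. So the increment of $\rho^2\nabla K$ also lies in $S(\tau\rho R^{N-2})$. These contributions are in $\Yc_{N+\delta}$ by \eqref{incl}.

Finally, since $\nabla h,\nabla v\in S(\rho)$,
$$\kappa(h+v)-\kappa(h)=\Delta v+\dv(C\nabla v)\quad\text{with a matrix }C\in S(\rho^2).$$
As $\nabla v\in\Yc_N$, both $\rho^2\nabla\dv(C\nabla v)$ and $g\rho^2\nabla v$ lie in $\rho^2\Yc_N$. The remaining term is $\rho^2\nabla\Delta v=\rho^2\Delta^2n$.
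\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:app}]
\textbf{Step 1: The leading profile.}
Let $m_0$ be the field that Lemma \ref{lem:reg} associates with $\mu_0$. Define $\psi_0$ by $\nabla\psi_0=-\pt m_0/\rho^2$. Then $m_0\in\Xc_{\ell-\varepsilon}$ and $\nabla\psi_0\in S(R^{\ell-1-\varepsilon}/\rho)$ for all $\varepsilon>0$. From the formula for $\mu_0$, $\ell\geq3$ and $|\log\rho|\lesssim1+|\log R|$, we get
$$m_0-\frac{t^\ell}d\,x\in S(\rho^3R^{1/2})\quad\text{on }\{|x|\leq r_0\}.$$
So $h=h_0+\dv m_0$ satisfies $h-\rho^2\in S(\rho^2R^{1/2})$, and $\nabla\psi_0\in S(\tau\rho/R)$.

Put $N'=\ell-1/16$. With constants independent of $r_0$, we have $h=\rho^2(1+O(r_0^{1/2}))$ for $|x|\leq r_0$, and $h=h_0+O(r_0^{N'})$ for $r_0\leq|x|\leq2r_0$. Hence $(m_0,\psi_0)$ is admissible if $r_0$ is small. Its first error is
$$E_1=(h-\rho^2)\nabla\psi_0+\Pi^\sharp(h)\psi_0\in\Zc_{N'+1/2}.$$
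For the second one, $(\pt\rho^2)\nabla\psi_0$ and $\rho^2\nabla K$ lie in $S(\tau\rho R^{N'-2})$. We expand $\kappa$ around $h_0$ as in Lemma \ref{lem:incr}, and we note that $\nabla(\kappa(h_0)-gh_0)$ is flat by \eqref{h0}. This gives $\rho^2\nabla E_2+Pm_0\in\Yc_{N'+1/8}$. By Lemmas \ref{lem:Tk} and \ref{lem:reg}, $Pm_0\in\Yc_{N'+1/8}$. So the pair has accuracy $\ell+\delta$.

\smallskip\noindent\textbf{Step 2: Iteration in powers of $R$.}
Suppose that $(m,\psi)$ is admissible, that $m$ and $\nabla\psi$ are radial fields, and that the accuracy is $N=\ell+j\delta$ with $j\geq1$. By Lemma \ref{lem:flux}$(iii)$, $E_1$ and $\rho^2\nabla E_2$ agree up to flat terms with radial fields $f_1\in\Zc_N$ and $f_2\in\Yc_N$. Since $N$ is irrational, Lemma \ref{lem:param} gives $n_j\in\Xc_N$ with
$$Pn_j-(f_2-\pt f_1)\in\Yc_{N+\delta}.$$
Multiplying $n_j$ by $\chi(R/r)$ changes $Pn_j$ by a flat term. Taking $r$ small, we may thus assume $|\dv n_j|\leq h/2$. Define $\theta_j$ by
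$$\rho^2\nabla\theta_j=-f_1-\pt n_j-(\dv n_j)\nabla\psi.$$
The right side is a radial field in $\Zc_N$. By Lemma \ref{lem:incr}, $(m+n_j,\psi+\theta_j)$ is admissible and has accuracy $N+\delta$.

We now sum as in Borel's lemma:
$$m=m_0+\sum_{j\geq1}\chi(R/r_j)n_j,\qquad\nabla\psi=\nabla\psi_0+\sum_{j\geq1}\chi(R/r_j)\nabla\theta_j.$$
The second sum is a radial field, hence a gradient. If $r_j\to0$ fast enough, then $h\gtrsim\rho^2$, and $(m,\nabla\psi)$ differs from the approximation of accuracy $N$ by an element of $\Xc_N\times S(R^{N-1}/\rho)$, for every $N=\ell+j\delta$. By Lemma \ref{lem:incr} the pair has every accuracy. So $E_1$ and $\nabla E_2$ are flat. We subtract from $\psi$ a primitive of $E_2(t,0)$, whose derivatives are bounded by powers of $1/t$. Then $E_2$ is flat as well.

\smallskip\noindent\textbf{Step 3: Iteration in powers of $t$.}
Suppose that $(E_1,E_2)=t^kf$ with $f\in\Fs$ and $k\geq0$. Add to $(m,\psi)$ the term
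$$-\chi(t/r)\,\frac{t^{k+1}}{k+1}\,f(0,x)\in t^{k+1}\Fs,$$
with $r$ so small that $h$ remains a layer. By Lemma \ref{lem:flux}, each of $\Pi(h)\psi$, $K$ and $\kappa(h)-gh$ changes by an element of $t^{k+1}\Fs$. Also $f-f(0,\cdot)\in t\Fs$. So the new errors lie in $t^{k+1}\Fs$.

We sum these corrections by Borel's lemma in $t$, with values in the smooth functions of $x$ that vanish to infinite order at $0$. The cutoffs are chosen so that $h$ remains a layer. The resulting errors lie in $\bigcap_kt^k\Fs$. The total correction is flat and vanishes at $t=0$, so $(i)$ follows from Steps 1 and 2.
\end{proof}

\section{Proof of Theorem \ref{thm} assuming the bound on the remainder.}\label{sec:3}

The following proposition is proved in Section \ref{sec:4}.

\begin{proposition}[Uniform bound on the remainder]\label{prop:bound}
There is $T\in(0,r_0)$ with the following property. Let $0<t_*<t^*\leq T$, and let $U=(h,\psi)$ be a smooth solution of \eqref{WW} on $[t_*,t^*)$ with $U(t_*)=\tilde U(t_*)$. Then on this interval
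$$h\geq\tilde h/2,\qquad|U-\tilde U|_a\leq C_{a,N}t^N\quad\text{for all }a,N\geq0,$$
with constants independent of $t_*$ and $t^*$.
\end{proposition}

\subsection{Construction of the solution.}
Let $t_n\downarrow0$. By (LE) there is a smooth solution $U_n$ with $U_n(t_n)=\tilde U(t_n)$. As long as $t\leq T$, Proposition \ref{prop:bound} bounds all its Sobolev norms and keeps its depth positive. So $U_n$ has a smooth limit at the end of any interval of existence, and (LE) extends it to $[t_n,T]$. By the equation and the Arzel\`a--Ascoli theorem, a subsequence converges to a smooth solution $U$ on $(0,T]$ which obeys the same bounds. Lemma \ref{lem:rough} then controls the time derivatives, and
\begin{equation}\label{close}
U-\tilde U=O(t^\infty).
\end{equation}
By the same lemma and Laplace's equation, the two velocity potentials differ by $O(t^\infty)$ in the variables $(x,\zeta)$. It is therefore enough to check $(i)$--$(iv)$ for $\tilde U$, and then to reverse time.

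\subsection{Description of the singularity.}
Items $(i)$ and $(ii)$ follow from Proposition \ref{prop:app}$(i)$, since $r_0$ may be taken as small as we wish. By Lemma \ref{lem:flux}$(i)$, $\nabla\tilde\psi\in S(\nu)$ implies $|u|\lesssim\nu$ and $|\nabla_{x,z}u|\lesssim\nu/\rho$. By \eqref{appbounds} and $R\lesssim\rho^{2/\ell}$,
\begin{equation}\label{gradu}
|u|\lesssim1,\qquad|\nabla_{x,z}u|\lesssim\min\big\{t^{-1},\ \rho^{-(2+2\varepsilon)/\ell}\big\}.
\end{equation}
At $x=0$ the depth is $t^\ell(1+O(t^\delta))$. The vertical velocity is zero on the bottom, and on the surface it equals $\pt h+\nabla\phi\cdot\nabla h=\ell t^{\ell-1}(1+O(t^\delta))$. Together with \eqref{gradu}, this gives $(iii)$.

Two points of $\Omega_t$ can be joined by a path along a surface $z=\zeta h(x)$ and a vertical segment, both of length at most a constant times their distance. We have $\rho\geq|x|_*$, and the vertical segment has length $O(\rho)$. Integrating \eqref{gradu} along this path gives the H\"older bound on $u$.

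Finally, $\kappa(\tilde h)=\pt\tilde\psi+g\tilde h+K+O(t^\infty)$. By \eqref{appbounds},
$$\nabla\kappa(\tilde h)\in S(R^{\ell-2-\varepsilon}/\rho+\rho)\subset S(\rho^{1-\beta}),\qquad\beta=\frac{4+2\varepsilon}\ell.$$
For small $\varepsilon$ we have $\beta\in(0,2)\setminus\{1\}$, and so $\kappa(\tilde h)$ is bounded in $C^{2-\beta}$. Since $\tilde h$ is bounded in $C^2$, Schauder estimates bound it in $C^{4-\beta}$. This proves $(iv)$ and Theorem \ref{thm}. \qed

\section{Control of the remainder.}\label{sec:4}

Let $U$ be as in Proposition \ref{prop:bound}, and put $W=U-\tilde U$ and $W_j=\pt^jW$. We will choose $N_0$ large and then $T$ small. We work on an interval $[t_*,t_1]$ on which
\begin{equation}\label{boot}
|W|_2\leq t^{N_0}.
\end{equation}
We also fix $N\geq N_0$ such that $|W|_2\lesssim t^N$ there; at first $N=N_0$. We set
$$w_a=|W|_a+t^{2N}.$$
This is a nondecreasing, log-convex function of $a$, and $w_2\lesssim t^N$.

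\emph{The letter $M$ denotes exponents which may change from line to line and may depend on the number of derivatives, but never on $N_0$ or $N$.} Implicit constants may depend on $N$. Nothing depends on $t_*$ or $t_1$.

Let $\Hc=H''(U)$ and $\tilde\Hc=H''(\tilde U)$. These operators are symmetric, and $F'(U)=\Jc\Hc$. If $B$ is symmetric and $\Jc B$ maps $\Hb^1$ to $\Hb^0$, then $\la B\cdot,\cdot\ra$ is bounded on $\Hb^1\times\Hb^{-1}$. By symmetry and interpolation it is bounded on $\Hb^a\times\Hb^{-a}$ for $|a|\leq1$. Hence Lemma \ref{lem:rough} gives, as forms on $\Hb^0\times\Hb^0$,
\begin{equation}\label{forms}
\Hc,\ \tilde\Hc,\ \pt\tilde\Hc,\ \pt^2\tilde\Hc=O(t^{-M}),\qquad
\Hc-\tilde\Hc,\ \pt(\Hc-\tilde\Hc)=O\big(t^{-M}(|W|_1+|W_1|_1)\big).
\end{equation}
In the same way, $F'(U)$ maps $\Hb^{2/3}$ to $\Hb^{-1/3}\subset L^2\times L^2$ with norm $O(t^{-M})$.

\subsection{The energy norm.}

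\begin{lemma}\label{lem:low}
If $N_0$ is large, then $w_0\lesssim t^{2N-M}$.
\end{lemma}

\begin{proof}
Write $W=(\eta,\theta)$, and use the notation of Appendix \ref{app:A}. By Lemma \ref{lem:rough},
$$\pt W=\Jc\tilde\Hc W+f,\qquad|f|_0\lesssim t^{2N-M},$$
and the first component $f_1$ has zero mean. The Hessian does not control $\|\eta/R\|$, so we also follow the displaced mass. Define a vector field $n$ by
$$\pt n=-\Pi(\tilde h)\vartheta-V\eta+\nabla\Delta^{-1}f_1,\qquad n(t_*)=0.$$
By \eqref{shape}, $\eta=\dv n$. An integration by parts gives
$$\|\eta/R\|^2\lesssim\|n/R^2\|\big(\|\nabla\eta\|+\|\eta/R\|\big).$$
So $\|\eta/R\|^2\leq\varepsilon\|\nabla\eta\|^2+C_\varepsilon\|n/R^2\|^2$ for all $\varepsilon>0$. By Lemma \ref{lem:coer}, for a large constant $\Lambda$,
$$\Es_0:=\la\tilde\Hc W,W\ra+\Lambda\|n/R^2\|^2\geq c\big(\Dc(W)+\|n/R^2\|^2\big).$$

The Cauchy--Schwarz inequality in $z$ gives $\|\Pi(\tilde h)\vartheta/\rho\|\lesssim\|\vartheta\|_G$. Also $|V|\lesssim\rho/R$ and $R^2\gtrsim t\rho$. Hence
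$$\|\pt n/R^2\|\leq Ct^{-1}\Dc(W)^{1/2}+Ct^{-2}|f|_0.$$
Since $\Jc$ is skew-symmetric,
$$\frac d{dt}\la\tilde\Hc W,W\ra=\la\pt\tilde\Hc\,W,W\ra+2\la\tilde\Hc W,f\ra.$$
The operator $\tilde\Hc$ annihilates $(0,1)$. So \eqref{forms} and \eqref{crude} give $|\la\tilde\Hc W,Z\ra|\lesssim t^{-M}\Es_0^{1/2}|Z|_0$ for every $Z$. Using Lemma \ref{lem:coer} and $\pt R\geq0$, we find
$$\frac{d\Es_0}{dt}\leq\frac{C_0}t\Es_0+O(t^{2N-M})\Es_0^{1/2},\qquad\Es_0(t_*)=0,$$
where $C_0$ depends only on $\tilde U$. For $N_0$ large, Gronwall's lemma gives $\Es_0^{1/2}\lesssim t^{2N-M}$. Finally,
$$\frac d{dt}\int\theta=-\la\tilde\Hc W,(1,0)\ra+\int f_2=O(t^{2N-M}),$$
and \eqref{crude} completes the proof.
\end{proof}

\subsection{Time derivatives and space derivatives.}

\begin{lemma}\label{lem:equiv}
For $j\geq0$ and $a\in\frac13\mathbb N$ we have $|W_j|_a\lesssim t^{-M}w_{j+a}$. For integers $k\geq2$,
\begin{equation}\label{equiv}
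w_k\lesssim t^{-M}\big(|W_k|_0+w_0\big),\qquad\|W_k\|\lesssim t^{-M}w_{k-1/3}.
\end{equation}
\end{lemma}

\begin{proof}
Give $\partial=\pt^j\partial_x^\alpha$ the order $o=j+\frac23|\alpha|$, and let $b\in\{0,\frac13\}$. If $a=\frac23n+b$ with $n\in\mathbb N$, then $|Y|_a\simeq\sum_{|\alpha|\leq n}|\partial_x^\alpha Y|_b$.

We have $\pt W=F(U)-F(\tilde U)-e$, and $F$ commutes with translations. For $o>0$ the chain rule gives
\begin{equation}\label{chain}
\partial\pt W=F'(U)\partial W+r_\partial.
\end{equation}
Here $r_\partial+\partial e$ is a finite sum of terms $\Gamma(\partial_1W,\dots,\partial_pW)$ with $p\geq1$. The orders $o_i\geq0$ of the $\partial_i$ satisfy
$$\sum o_i\leq o,\qquad o_i\leq o-\tfrac23.$$
Each $\Gamma$ is a derivative of $F$ at $U$, or an average of such derivatives between $\tilde U$ and $U$, with derivatives of $\tilde U$ in its other slots. By Lemma \ref{lem:rough}, it maps $(\Hb^{b+1})^p$ to $\Hb^b$ with norm $O(t^{-M})$.

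Log-convexity gives
\begin{equation}\label{convex}
w_{a_1}\cdots w_{a_q}\leq w_2^{q-1}\,w_{2+\sum(a_i-2)}\qquad\text{if all }a_i\geq2.
\end{equation}
Put $a_i=o_i+b+1$. Each $a_i$ is at most $o+b+\frac13$. If $q\geq2$ of them exceed $2$, then the sum over these satisfies
$$2+\sum(a_i-2)\leq2+o+q(b-1)\leq o+b+\tfrac13.$$
As $w_2\lesssim1$, we get $\prod w_{a_i}\lesssim w_{o+b+1/3}$ in all cases.

Suppose that the first claim holds for at most $j$ time derivatives. It is trivial for $j=0$. Then for $\partial=\pt^j\partial_x^\alpha$,
\begin{equation}\label{rem}
|r_\partial|_b\lesssim t^{-M}w_{o+b+1/3}.
\end{equation}
With \eqref{chain}, and the mean value theorem when $o=0$, this gives the claim for $j+1$. So the first claim and \eqref{rem} hold in general.

For $N_0$ large and $T$ small, \eqref{boot} allows us to replace $\tilde U$ by $U$ in \eqref{elliptic} for the two values $b=0,\frac13$. Let $0\leq j<k$ and write $k-j-1=\frac23n+b$. We apply \eqref{elliptic} to $\pt^j\partial_x^\alpha W$ for $|\alpha|\leq n$, and use \eqref{chain} and \eqref{rem}. The term with $j=|\alpha|=0$ is directly bounded by $w_{k-2/3}$. We obtain
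$$|W_j|_{k-j}\lesssim t^{-M}\big(|W_{j+1}|_{k-j-1}+w_{k-2/3}\big).$$
Chaining these bounds gives $w_k\lesssim t^{-M}(|W_k|_0+w_{k-2/3})$. Log-convexity and Young's inequality then give the first bound in \eqref{equiv}. The second follows from \eqref{chain} and \eqref{rem} with $\partial=\pt^{k-1}$, because $\|F'(U)W_{k-1}\|\lesssim t^{-M}|W_{k-1}|_{2/3}$.
\end{proof}

\subsection{Monotonicity for the high norms.}

For a large constant $C_1$, set
$$\Nc(Z)=\la\Hc Z,Z\ra+C_1t^{-2}\|Z\|^2.$$
By \eqref{forms} and Lemma \ref{lem:equiv} with $N=N_0$, the forms $\Hc-\tilde\Hc$ and $\pt(\Hc-\tilde\Hc)$ are $O(t^{N_0-M})$. So for $N_0$ large and $T$ small, Lemma \ref{lem:coer} and \eqref{crude} give
\begin{equation}\label{sharp}
|Z|_0^2\lesssim t^{-M}\Nc(Z),\qquad|\la\pt\Hc\,Z,Z\ra|+|\la\pt\tilde\Hc\,Z,Z\ra|\leq\frac{C_2}t\,\Nc(Z),
\end{equation}
where $C_2$ depends only on $\tilde U$.

\begin{proposition}\label{prop:high}
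For each integer $k\geq2$ there is $N(k)$ such that, if $N\geq N(k)$, then $w_k\lesssim t^{2N-M}$.
\end{proposition}

\begin{proof}
Let $Z=W_k$ and $Y=W_{k-1}$, and consider \eqref{chain} with $\partial=\pt^k$ and $b=0$. By Lemma \ref{lem:equiv} and \eqref{convex}, the terms with $p\geq2$ are $O(t^{-M}w_2w_k)$ in $\Hb^0$. The terms with $p=1$ are $O(t^{-M}w_{k-1})$, except for $kF''(U)(\pt\tilde U,Y)$. Replacing $U$ by $\tilde U$ in this term costs $O(t^{-M}w_1w_k)$. Hence
$$\pt Z=\Jc\big(\Hc Z+k\,\pt\tilde\Hc\,Y\big)+r,\qquad|r|_0\lesssim t^{-M}(w_{k-1}+w_2w_k).$$
The term containing $Y$ is of top order, so we include it in the energy:
$$\Es_k=\frac12\la\Hc Z,Z\ra+k\la\pt\tilde\Hc\,Y,Z\ra.$$
Since $\pt Y=Z$ and $\Jc$ is skew-symmetric,
$$\frac{d\Es_k}{dt}=\frac12\la\pt\Hc\,Z,Z\ra+k\la\pt\tilde\Hc\,Z,Z\ra+k\la\pt^2\tilde\Hc\,Y,Z\ra+\la\Hc Z+k\,\pt\tilde\Hc\,Y,\ r\ra.$$
Write $\Nc=\Nc(Z)$. From \eqref{forms}, \eqref{sharp} and Lemma \ref{lem:equiv},
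\begin{gather*}
\frac{d\Es_k}{dt}\leq\frac{kC_2}t\Nc+O\big(t^{-M}(w_kw_{k-1}+w_2w_k^2)\big),\\
\Nc=2\Es_k+O(t^{-M}w_kw_{k-1/3}),\qquad w_k^2\lesssim t^{-M}(\Nc+w_0^2).
\end{gather*}
We have $w_{k-1/3}\leq w_k^{1-1/(3k)}w_0^{1/(3k)}$. By Young's inequality, any term $O(t^{-M}w_kw_{k-1/3})$ is therefore at most $\frac12\Nc+O(t^{-M}w_0^2)$, with a larger $M$. If $N$ is large, then also $t^{-M}w_2w_k^2\lesssim\Nc+w_0^2$. With Lemma \ref{lem:low} we get
$$\Nc\leq4\Es_k+O(t^{4N-M}),\qquad\frac{d\Es_k}{dt}\leq\Big(\frac{4kC_2}t+C\Big)\Es_k+O(t^{4N-M}).$$
Since $W(t_*)=0$, we have $w_k(t_*)=t_*^{2N}$ and $|\Es_k(t_*)|\lesssim t_*^{4N-M}$. If $4N-M>4kC_2$, Gronwall's lemma gives $\Es_k\lesssim t^{4N-M}$, uniformly in $t_*$. The bound on $w_k$ follows.
\end{proof}

\subsection{Conclusion of Proposition \ref{prop:bound}.}
Let $M_2$ be the exponent in Proposition \ref{prop:high} for $k=2$. Fix $N_0>\max\{N(2),M_2,\ell\}$, large enough for the arguments above. With $N=N_0$ and $T$ small, we get
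$$|W|_2\leq Ct^{2N_0-M_2}\leq\tfrac12t^{N_0}.$$
Since $W(t_*)=0$, \eqref{boot} holds on all of $[t_*,t^*)$ by continuity. As $\tilde h\gtrsim t^\ell$, it implies $h\geq\tilde h/2$ for $T$ small.

From now on $T$ is fixed. Proposition \ref{prop:high} improves $|W|_2\lesssim t^N$ to $|W|_2\lesssim t^{2N-M_2}$ for any $N\geq N_0$. By iteration, $|W|_2\lesssim t^N$ for all $N$. So Proposition \ref{prop:high} applies for every $k$ and all large $N$. \qed

\appendix

\section{Coercivity of the Hessian.}\label{app:A}

Here $(h,\psi)=\tilde U$ and $G=G(h)$. Put
$$B=\frac{G\psi+\nabla h\cdot\nabla\psi}{1+|\nabla h|^2},\qquad V=\nabla\psi-B\nabla h.$$
By \eqref{appbounds} and Lemma \ref{lem:flux}, $B\in S(\rho^2/R)$ and $V\in S(\rho/R)$. For $Z=(\eta,\theta)$ we set
$$\vartheta=\theta-B\eta,\qquad\|\vartheta\|_G^2=\la G\vartheta,\vartheta\ra,\qquad\Dc(Z)=\|\vartheta\|_G^2+\|\nabla\eta\|^2+\|\eta/R\|^2.$$
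The shape derivative formula \cite[Chapter 3]{Lannes} says that the variation of $G(h)\psi$ in the direction $Z$ is
\begin{equation}\label{shape}
\dot G=G\vartheta-\dv(V\eta).
\end{equation}
It follows that the variation of $K$ is $V\cdot(\nabla\theta-B\nabla\eta)-B\dot G$. The variation of $\kappa$ is $\dv(\Ac\nabla\eta)$, where the matrix $\Ac=\Ac(\nabla h)$ is uniformly positive because $\nabla h$ is bounded. Therefore
\begin{equation}\label{hess}
\la\tilde\Hc Z,Z\ra=\|\vartheta\|_G^2+2\int\eta V\cdot\nabla\vartheta+\int\Ac\nabla\eta\cdot\nabla\eta+\int(g+V\cdot\nabla B)\eta^2.
\end{equation}
By Dirichlet's principle, $\|\vartheta\|_G^2$ is the minimum of
\begin{equation}\label{dirichlet}
\int_{\Td}\int_0^1\Big(h|\nabla\varphi|^2-2\zeta\pz\varphi\,\nabla h\cdot\nabla\varphi+\frac{1+\zeta^2|\nabla h|^2}h|\pz\varphi|^2\Big)d\zeta\,dx
\end{equation}
over all $\varphi$ with $\varphi|_{\zeta=1}=\vartheta$. The integrand is uniformly comparable to $h|\nabla\varphi|^2+h^{-1}|\pz\varphi|^2$. Since $t^\ell\lesssim h\lesssim1$, the trace theorem gives
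\begin{equation}\label{crude}
|Z|_0^2\lesssim t^{-M}\Big(\Dc(Z)+\Big|\int\theta\Big|^2\Big).
\end{equation}

\begin{lemma}\label{lem:coer}
There are $c,C>0$, independent of $t$, such that
$$\la\tilde\Hc Z,Z\ra\geq c\,\Dc(Z)-C\|\eta/R\|^2,\qquad|\la\pt\tilde\Hc\,Z,Z\ra|\leq\frac Ct\,\Dc(Z).$$
\end{lemma}

\begin{proof}
Let $\varphi$ be the minimizer in \eqref{dirichlet}. For a vector field $X(x)$ and $k\geq1$,
$$\int X\cdot\nabla\vartheta\,dx=\iint\big(k\zeta^{k-1}X\cdot\nabla\varphi-\zeta^k\dv X\,\pz\varphi\big)d\zeta\,dx.$$
This is bounded by $C\|\vartheta\|_G(k\|X/\rho\|+k^{-1/2}\|\rho\dv X\|)$. Taking $X=\eta V$, we get
\begin{equation}\label{cross}
\Big|\int\eta V\cdot\nabla\vartheta\Big|\leq C\|\vartheta\|_G\big(k\|\eta/R\|+k^{-1/2}\|\nabla\eta\|\big).
\end{equation}
This holds for any function $\vartheta$, and also with $t\pt V$ in place of $V$. Since $V\cdot\nabla B$ is bounded, the first claim follows from \eqref{hess} and \eqref{cross} with $k$ large.

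For the second claim we differentiate \eqref{hess} with $Z$ fixed. We have $|\pt h|\lesssim h/t$ and $|\pt\nabla h|\lesssim1$. By minimality, only the coefficients of \eqref{dirichlet} contribute to $\la\pt G\,\vartheta,\vartheta\ra$, and so this term is $O(t^{-1}\|\vartheta\|_G^2)$. Next, $\pt\vartheta=-\eta\,\pt B$ with $\pt B\in S(1)$. Testing \eqref{dirichlet} with a function independent of $\zeta$ gives
$$\|\pt\vartheta\|_G\lesssim\|\rho\nabla(\eta\,\pt B)\|\lesssim\|\eta\|_{H^1}.$$
Together with \eqref{cross}, this bounds the derivative of the first two terms of \eqref{hess}. For the last two terms we use $|\pt\Ac|+|\pt(V\cdot\nabla B)|\lesssim1/t$.
\end{proof}

\section{Bounds with polynomial loss.}

\begin{lemma}\label{lem:rough}
Let $b\geq0$ and $\sigma=\frac32(b+1)$. There is $M$ such that the following holds for small $t$.

\noindent $(i)$ On the complex ball of radius $t^M$ around $\tilde U(t)$ in $\Hb^{b+1}$, the maps
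$$U\mapsto\nabla_{x,\zeta}\big[\phi(x,\zeta h)\big]\in L^2_\zeta H^\sigma_x,\qquad U\mapsto F(U)\in\Hb^b$$
are holomorphic and bounded by $t^{-M}$. By Cauchy's formula, each of their derivatives is bounded by a power of $1/t$ on the ball of half that radius.

\noindent $(ii)$ For all $Y\in\Hb^{b+1}$,
\begin{equation}\label{elliptic}
|Y|_{b+1}\lesssim t^{-M}\big(|F'(\tilde U)Y|_b+|Y|_b\big).
\end{equation}
\end{lemma}

\begin{proof}
$(i)$ Write the integrand of \eqref{dirichlet} as $\Mc(h)\nabla_{x,\zeta}\varphi\cdot\nabla_{x,\zeta}\varphi$. For $h=\tilde h$, the ellipticity constants and all derivatives of $\Mc$ are bounded by powers of $1/t$. Given a field $X$, let $\varphi$ vanish on $\{\zeta=1\}$ and solve
$$\iint\Mc(\tilde h)\nabla_{x,\zeta}\varphi\cdot\nabla_{x,\zeta}\xi=\iint X\cdot\nabla_{x,\zeta}\xi\quad\text{for all $\xi$ vanishing on }\{\zeta=1\}.$$
For each $s\geq0$, the map $X\mapsto\nabla_{x,\zeta}\varphi$ has norm $O(t^{-M})$ on $L^2_\zeta H^s_x$. For $s=0$ this is the energy estimate. Integer $s$ follow by differentiation in $x$, and other $s$ by interpolation.

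Now $\Hb^{b+1}=H^{\sigma+1}\times H^{\sigma+1/2}$, and $H^\sigma$ is an algebra because $\sigma>d/2$. So $\Mc(h)-\Mc(\tilde h)$ is holomorphic in $h$, and it acts on $L^2_\zeta H^\sigma_x$ with norm $O(t^{-M}\|h-\tilde h\|_{H^{\sigma+1}})$. We lift $\psi$ by $e^{(\zeta-1)|\nabla|}\psi$ and sum a Neumann series. This proves the claim for the flattened potential $\varphi$. The identity
$$\la G(h)\psi,f\ra=\iint\Mc(h)\nabla_{x,\zeta}\varphi\cdot\nabla_{x,\zeta}\big(e^{(\zeta-1)|\nabla|}f\big)$$
then proves it for $G(h)\psi\in H^{\sigma-1/2}$. The terms $\kappa$ and $K$ take values in $H^{\sigma-1}$, because for $d\leq2$ and $\sigma\geq3/2$,
$$H^{\sigma-1/2}\cdot H^{\sigma-1/2}\subset H^{\sigma-1},\qquad H^\sigma\cdot H^{\sigma-1}\subset H^{\sigma-1}.$$

$(ii)$ The same linear argument shows that $G(\tilde h):H^{s+1/2}\to H^{s-1/2}$ has norm $O(t^{-M})$ for $s\geq0$. Applied to the Neumann problem, it gives
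$$\|\theta\|_{H^{\sigma+1/2}}\lesssim t^{-M}\big(\|G(\tilde h)\theta\|_{H^{\sigma-1/2}}+\|\theta\|\big).$$
The operator $\dv(\Ac\nabla\cdot)$ satisfies the corresponding second order estimate. Let $Y=(\eta,\theta)$. By the formulas of Appendix \ref{app:A},
$$\big|F'(\tilde U)Y-\big(G(\tilde h)\theta,\ \dv(\Ac\nabla\eta)\big)\big|_b\lesssim t^{-M}|Y|_{b+2/3}.$$
Interpolating $|Y|_{b+2/3}$ between $|Y|_b$ and $|Y|_{b+1}$ gives \eqref{elliptic}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABZ} T. Alazard, N. Burq and C. Zuily, On the water-wave equations with surface tension, \emph{Duke Math. J.} 158 (2011).

\bibitem{ABB} R. Almgren, A. Bertozzi and M. P. Brenner, Stable and unstable singularities in the unforced Hele-Shaw cell, \emph{Phys. Fluids} 8 (1996).

\bibitem{BMP} H. Bahouri, A. Marachli and G. Perelman, Blow-up dynamics for the hyperbolic vanishing mean curvature flow of surfaces asymptotic to a Simons cone, \emph{J. Eur. Math. Soc.} 23 (2021).

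\bibitem{BT} J. C. Burton and P. Taborek, Two-dimensional inviscid pinch-off: an example of self-similarity of the second kind, \emph{Phys. Fluids} 19 (2007).

\bibitem{CCGGP} A. Carballeira, G. Castro-L\'opez, E. Garc\'ia-Ju\'arez, J. G\'omez-Serrano and M. Pasquariello, Self-similar solutions for capillary water waves, arXiv:2611.31192.

\bibitem{CCFGG12} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo and J. G\'omez-Serrano, Finite time singularities for water waves with surface tension, \emph{J. Math. Phys.} 53 (2012).

\bibitem{CCFGG13} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo and J. G\'omez-Serrano, Finite time singularities for the free boundary incompressible Euler equations, \emph{Ann. of Math.} 178 (2013).

\bibitem{CEG} D. C\'ordoba, A. Enciso and N. Grubic, Finite-time singularity formation for angled-crested water waves, \emph{Duke Math. J.} (2026).

\bibitem{CS07} D. Coutand and S. Shkoller, Well-posedness of the free-surface incompressible Euler equations with or without surface tension, \emph{J. Amer. Math. Soc.} 20 (2007).

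\bibitem{CS14} D. Coutand and S. Shkoller, On the finite-time splash and splat singularities for the 3-D free-surface Euler equations, \emph{Comm. Math. Phys.} 325 (2014).

\bibitem{CS16} D. Coutand and S. Shkoller, On the impossibility of finite-time splash singularities for vortex sheets, \emph{Arch. Ration. Mech. Anal.} 221 (2016).

\bibitem{FIL} C. Fefferman, A. D. Ionescu and V. Lie, On the absence of splash singularities in the case of two-fluid interfaces, \emph{Duke Math. J.} 165 (2016).

\bibitem{GG} Z. Geng and R. Granero-Belinch\'on, A unified approach towards the impossibility of finite time vanishing depth for incompressible free boundary flows, arXiv:2202.11943.

\bibitem{GIN} T. Ghoul, S. Ibrahim and V. T. Nguyen, On the stability of type II blowup for the 1-corotational energy supercritical harmonic heat flow, \emph{Anal. PDE} 12 (2019).

\bibitem{HV} M. A. Herrero and J. J. L. Vel\'azquez, Explosion de solutions d'\'equations paraboliques semilin\'eaires supercritiques, \emph{C. R. Acad. Sci. Paris} 319 (1994).

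\bibitem{KST} J. Krieger, W. Schlag and D. Tataru, Renormalization and blow up for charge one equivariant critical wave maps, \emph{Invent. Math.} 171 (2008).

\bibitem{Lannes} D. Lannes, \emph{The Water Waves Problem: Mathematical Analysis and Asymptotics}, Math. Surveys Monogr. 188, Amer. Math. Soc., 2013.

\bibitem{LP} J.-G. Liu and R. L. Pego, In search of local singularities in ideal potential flows with free surface, arXiv:2108.00445.

\bibitem{LY} T. Luo and S. Yang, Cavity collapse and kinetic energy concentration in three-dimensional free-boundary Euler flow, arXiv:2610.23605.

\bibitem{Merle} F. Merle, Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity, \emph{Comm. Math. Phys.} 129 (1990).

\bibitem{MRR} F. Merle, P. Rapha\"el and I. Rodnianski, Type II blow up for the energy supercritical NLS, \emph{Camb. J. Math.} 3 (2015).

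\bibitem{MRT} M. Ming, F. Rousset and N. Tzvetkov, Multi-solitons and related solutions for the water-waves system, \emph{SIAM J. Math. Anal.} 47 (2015).

\bibitem{Per} G. Perelman, Blow up dynamics for equivariant critical Schr\"odinger maps, \emph{Comm. Math. Phys.} 330 (2014).

\bibitem{PN} T. de Poyferr\'e and Q.-H. Nguyen, A paradifferential reduction for the gravity-capillary waves system at low regularity and applications, \emph{Bull. Soc. Math. France} 145 (2017).

\bibitem{RS} P. Rapha\"el and R. Schweyer, Quantized slow blow-up dynamics for the corotational energy-critical harmonic heat flow, \emph{Anal. PDE} 7 (2014).

\bibitem{Sch} B. Schweizer, On the three-dimensional Euler equations with a free boundary subject to surface tension, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 22 (2005).

\bibitem{Zak} V. E. Zakharov, Stability of periodic waves of finite amplitude on the surface of a deep fluid, \emph{J. Appl. Mech. Tech. Phys.} 9 (1968).

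\bibitem{TF} \emph{Finite-time rupture for the thin-film equation for $0<n<1$}, preprint, arXiv:2612.11577.

\end{thebibliography}

\end{document}
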